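\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\tfrac{i}{2}\partial\bar\partial}

\begin{document}

\title{Locally minimizing closed geodesics in K3 surfaces and other Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no Ricci-flat metric on a K3 surface has a closed geodesic that locally minimizes length. This disproves a conjecture of P.~Gao and M.\,R.~Douglas. In contrast, we construct locally minimizing closed geodesics in simply connected compact manifolds with holonomy $SU(3)$ and $G_2$. We also exhibit a Calabi--Yau threefold in which such geodesics have bounded length, so the growth rate predicted by the conjecture fails in real dimension six as well.

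The constructions place H.\,Y.~Cheng's twisted tubes inside flat orbifolds. In a K3 surface parallel transport cannot twist in this way, and as a result the inverse square of the length of a geodesic loop is a subharmonic function of its basepoint.
\end{abstract}

2020 \emph{Mathematics Subject Classification.} Primary 53C22; Secondary 53C25, 53C26, 53C29

\section{Introduction}

\subsection{Closed geodesics in K3 surfaces}

Can a rubber band come to rest on a K3 surface? That is, can a Ricci-flat K3 surface contain a \emph{locally minimizing} closed geodesic, one that is no longer than any nearby loop? A flat torus of dimension $D$ has on the order of $L^D$ families of such geodesics of length at most $L$, but it owes them to its fundamental group. Guided by the winding states of nonlinear sigma models, P.~Gao and M.\,R.~Douglas \cite{GD} conjectured that compact non-flat Calabi--Yau manifolds behave in the same way: such a manifold of real dimension $D$ should contain locally minimizing closed geodesics, and the number of them with length less than $L$ should grow like $L^D$. They named K3 surfaces and quintic threefolds as examples.

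We prove that the conjecture fails for every Ricci-flat K3 surface.

\begin{theorem}\label{thm:K3}
A hyperk\"ahler 4-manifold that contains a locally minimizing closed geodesic is flat. In particular, no Ricci-flat metric on a K3 surface has a locally minimizing closed geodesic.

Furthermore, the injectivity radius of every Ricci-flat K3 surface equals its conjugate radius.
\end{theorem}

(The first statement does not assume completeness. The last one implies that the injectivity radius is at least $\pi/\sqrt{K}$, where $K$ is the maximum sectional curvature.)

Theorem~\ref{thm:K3} resembles the theorems of J.\,L.~Synge \cite{Synge} and W.~Klingenberg on orientable manifolds of even dimension and positive curvature, with a holonomy condition taking the place of positivity.

The closest earlier result is due to J.-P.~Bourguignon and S.-T.~Yau \cite{BY,Bou}: in a hyperk\"ahler 4-manifold, the curvature tensor vanishes along every closed geodesic of Morse index zero. Such a geodesic is therefore degenerate, and the second variation cannot tell whether it minimizes length. More recently, J.\,O.~Lye \cite{Lye} studied Kummer surfaces near the orbifold limit. He showed that closed geodesics of index zero stay away from the exceptional curves, and he examined symmetric situations in which such geodesics could occur. G.~Oliveira \cite{Oli} located closed geodesics in K3 surfaces near a collapsed limit and computed their indices. These results concern particular regions of the moduli space, whereas Theorem~\ref{thm:K3} covers all of it.

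\subsection{Closed geodesics in higher dimensions}

One might now suspect that no simply connected compact Ricci-flat manifold has a locally minimizing closed geodesic. The analogous suspicion about convex hypersurfaces was refuted by H.\,Y.~Cheng \cite{Cheng}. He found flat \emph{twisted tubes} in doubles of convex polytopes, whose core curves remain stable after the polytopes are smoothed. We carry his idea over to flat orbifolds and their Ricci-flat resolutions.

\begin{theorem}\label{thm:Existence}
\begin{enumerate}
\item There is a simply connected compact complex threefold that, for every $N$, has a Ricci-flat K\"ahler metric with holonomy $SU(3)$ and at least $N$ locally minimizing closed geodesics with distinct images.
\item There is a simply connected compact 7-manifold with holonomy $G_2$ that contains a simple and strictly stable closed geodesic.
\end{enumerate}
Furthermore, the geodesics in (1) persist under $C^0$-small changes of the metric, and the geodesic in (2) persists under $C^2$-small changes.
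\end{theorem}

(\emph{Strictly stable} means non-degenerate and of index zero.) To our knowledge, these are the first examples of locally minimizing closed geodesics in simply connected compact Ricci-flat manifolds.

Two ways to rescue the conjecture suggest themselves. One could ask only for index zero, or one could exclude K3 surfaces and keep the threefolds. Our last theorem shows that neither works.

\begin{theorem}\label{thm:IndexZero}
\begin{enumerate}
\item There is a Ricci-flat metric on a K3 surface that has no closed geodesic of index zero.
\item There is a simply connected compact Calabi--Yau threefold with holonomy $SU(3)$ whose closed geodesics of index zero have bounded length.
\end{enumerate}
Furthermore, in each case the same holds for all Ricci-flat metrics in a $C^\infty$ neighbourhood of the given one.
\end{theorem}

We do not know whether some threefold with holonomy $SU(3)$ has no locally minimizing closed geodesic at all, and our results do not address the quintic.

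\section{Summary of Key Ideas}

\subsection{Twisted tubes in flat orbifolds}

The core circle of a flat M\"obius strip is shorter than every other loop in its homotopy class, because a loop that leaves the core has to cross to the opposite side before it can close up. Cheng's twisted tubes have the same property: parallel transport around the core moves every nonzero normal vector. The resulting gap in length survives small changes of the metric. (M\"obius strips were used for a similar purpose on Alexandrov surfaces by J.~Rouyer and C.~V\^ilcu \cite{RV}.)

In a quotient of $\R^n$ by a crystallographic group, a twisted tube appears around the axis of a screw motion, provided that the axis misses the singular set. We need the quotient to be simply connected, so the group has to be generated by elements with fixed points. We will exhibit two groups that meet both requirements. Known theorems then resolve the singularities by Ricci-flat metrics that barely change the tube.

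In a K\"ahler manifold the normal field $J\gamma'$ is parallel along any geodesic $\gamma$, so it cannot be twisted. For threefolds we therefore let the core of the tube be a flat 2-torus, and we twist the remaining four directions.

\subsection{Subharmonic functions from untwisted parallel transport}

Consider a geodesic loop with initial and final unit tangent vectors $v_0$ and $v_1$, and let $P$ be the parallel transport along it. Cheng measures the twisting of the loop by its \emph{parallel defect operator}, which sends $e$ to the component of $Pe-e$ orthogonal to $v_1$. In his flat setting a large defect forces a large second variation of length.

We use the defect in the opposite direction. In a hyperk\"ahler 4-manifold, $P$ commutes with the quaternions and is therefore determined by $Pv_0=v_1$. So the entire defect is controlled by $v_1-v_0$, which is the gradient of the length $\ell$ of the loop as a function of its basepoint. This leads to the inequality
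\[
\Delta \ell\le 3|\nabla\ell|^2/\ell ,
\]
which says that $\ell^{-2}$ is subharmonic. The constant is sharp. If $G\subset SU(2)$ is finite, then the geodesic loops in the flat manifold $(\C^2\setminus\{0\})/G$ have lengths proportional to $|z|$, and $|z|^{-2}$ is harmonic. At a locally minimizing closed geodesic $\ell^{-2}$ has a local maximum, so the strong maximum principle applies, however degenerate the geodesic may be.

\subsection{Detecting curvature at complex times}

In a compact Ricci-flat manifold, closed geodesics of index zero whose lengths tend to infinity accumulate on a geodesic with $R(\cdot,\gamma')\gamma'=0$. To prove Theorem~\ref{thm:IndexZero} we exclude such geodesics from two resolved torus quotients. Away from the exceptional divisors, the leading term of the curvature is a sum over the fixed points in the torus and their translates. Along a line, this sum is a meromorphic function of time. For the holomorphic sectional curvature, the summands that share a pole have leading coefficients of the same sign. They cannot cancel, so the sum cannot vanish identically.

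\subsection{Organization of content}

Section~\ref{sec:Def} fixes terminology. Sections~\ref{sec:K3}, \ref{sec:Tubes} and~\ref{sec:IndexZero} prove Theorems~\ref{thm:K3}, \ref{thm:Existence} and~\ref{thm:IndexZero} respectively. Section~\ref{sec:Tubes} does not depend on the other two.

\section{Definitions and Notation}\label{sec:Def}

\subsection{Three notions of stability}

Manifolds are connected, and geodesics have unit speed. A closed geodesic $\gamma:\R/L\Z\to M$ is allowed to be a multiple cover. The \emph{index form} of a geodesic $\gamma$ is
\[
Q(V,W)=\int \ip{(V')^\perp,(W')^\perp}-\ip{R(V,\gamma')\gamma',W}\,dt ,
\]
where a prime denotes the covariant derivative and $\perp$ the component orthogonal to $\gamma'$. A closed geodesic $\gamma$
\begin{itemize}
\item is \emph{strictly stable} if $Q(V,V)>0$ for all periodic fields $V$ with $V^\perp\not\equiv0$;
\item is \emph{locally minimizing} if some open $C^0$ neighbourhood of $\gamma$ contains no shorter piecewise smooth loop;
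\item has \emph{index zero} if $Q(V,V)\ge0$ for all periodic fields $V$.
\end{itemize}
Each condition implies the next. We avoid the bare word ``stable,'' which refers to the first condition in \cite{Cheng} and to the third in \cite{Lye}.

\subsection{Holonomy and other terminology}

A 4-manifold is \emph{hyperk\"ahler} if it has parallel orthogonal complex structures $J_1,J_2,J_3$ with $J_1J_2=J_3$. We set $J_0=\mathrm{id}$. For every tangent vector $w$, the vectors $J_0w,\dots,J_3w$ are mutually orthogonal and have length $|w|$. Hyperk\"ahler manifolds are Ricci-flat. Every Ricci-flat metric on a K3 surface is hyperk\"ahler \cite{Hit}, and none is flat because the Euler characteristic is 24.

In a K\"ahler manifold, $H(v)=\ip{R(Jv,v)v,Jv}$ is the holomorphic sectional curvature of a unit vector $v$. The standard K\"ahler form on $\C^m$ is $\omega_0=\ddb|z|^2$. Our Laplacian is the trace of the Hessian. We write $\xi=e^{2\pi i/3}$.

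\section{K3 Surfaces}\label{sec:K3}

\subsection{Consequences of the second variation}

The two lemmas in this subsection are known; see \cite{BY,Bou} for closed geodesics and \cite{EO} for complete ones. We include the short proofs.

\begin{lemma}\label{lem:Vanishing}
Let $\gamma$ be a geodesic in a Ricci-flat $n$-manifold. Suppose that either
\begin{enumerate}
\item[(a)] $\gamma$ is closed, has index zero, and parallel transport around it is the identity; or
\item[(b)] $\gamma$ is defined on $\R$ and $Q(V,V)\ge0$ for all compactly supported $V$.
\end{enumerate}
Then $R(\cdot,\gamma')\gamma'=0$ along $\gamma$.
\end{lemma}

\begin{proof}
Let $E_1,\dots,E_{n-1}$ be a parallel orthonormal frame of $\gamma'^\perp$. In case (a) the frame is periodic, and we set $\vartheta_k\equiv1$. In case (b) we choose compactly supported functions $\vartheta_k$ that equal 1 on $[-k,k]$ and satisfy $\int(\vartheta_k')^2\to0$. Since the Ricci curvature vanishes,
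\[
\sum_a Q(\vartheta_kE_a,\vartheta_kE_a)=(n-1)\int(\vartheta_k')^2\longrightarrow0 .
\]
Each summand is non-negative, so each tends to zero. By the Cauchy--Schwarz inequality for $Q$, we get $Q(\vartheta_kE_a,V)\to0$ for every periodic, respectively compactly supported, field $V$. For large $k$ this quantity equals $-\int\ip{R(E_a,\gamma')\gamma',V}\,dt$. Hence $R(E_a,\gamma')\gamma'=0$.
\end{proof}

\begin{lemma}[Bourguignon--Yau]\label{lem:BY}
In a hyperk\"ahler 4-manifold, the curvature tensor vanishes at every point of a closed geodesic of index zero.
\end{lemma}

\begin{proof}
Parallel transport around the geodesic fixes its tangent vector $v$, so it fixes the basis $J_0v,\dots,J_3v$. Lemma~\ref{lem:Vanishing} gives $R(\cdot,v)v=0$. The three K\"ahler forms span $\Lambda^+$ and are parallel, so the curvature operator is a symmetric form on $\Lambda^-$. The map $w\mapsto(v\wedge w)^-$ is an isomorphism from $v^\perp$ to $\Lambda^-$. Thus the vanishing of $\ip{R(w,v)v,w}$ for all $w$ forces the curvature operator to vanish.
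\end{proof}

\subsection{The length of a geodesic loop}

Let $\gamma:[0,L]\to M$ be a geodesic loop based at $x_0$, and suppose that no $\gamma(t)$ with $0<t\le L$ is conjugate to $\gamma(0)$. The map $(x,w)\mapsto(x,\exp_xw)$ is then a local diffeomorphism near $(x_0,L\gamma'(0))$. So for $x$ in a small ball $U$ around $x_0$ there is a geodesic loop $\gamma_x$ based at $x$, depending smoothly on $x$, with $\gamma_{x_0}=\gamma$. After shrinking $U$, each $\gamma_x$ is also free of points conjugate to its initial point. Let $\ell(x)$ be the length of $\gamma_x$. The first variation formula gives
\begin{equation}\label{eq:Gradient}
\nabla\ell(x)=\gamma_x'(\ell(x))-\gamma_x'(0).
\end{equation}

\begin{proposition}\label{prop:Subharmonic}
If $M$ is a hyperk\"ahler 4-manifold, then $\ell^{-2}$ is subharmonic on $U$.
\end{proposition}

\begin{proof}
Fix $x\in U$, and write $\ell=\ell(x)$ and $v(t)=\gamma_x'(t)$. Given $e\in T_xM$, move the basepoint along the geodesic $s\mapsto\exp_x(se)$. The corresponding loops form a variation of $\gamma_x$ by a Jacobi field $Y$ with $Y(0)=Y(\ell)=e$. The boundary terms in the second variation formula vanish because the basepoint moves along a geodesic, so $\operatorname{Hess}\ell(e,e)=Q(Y,Y)$. There are no conjugate points, so the index lemma gives
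\begin{equation}\label{eq:IndexLemma}
\operatorname{Hess}\ell(e,e)\le Q(V,V)\qquad\text{whenever } V(0)=V(\ell)=e .
\end{equation}

Let $Z$ be the parallel field along $\gamma_x$ with $Z(\ell)=v(0)-v(\ell)$. By \eqref{eq:Gradient}, $|Z|=|\nabla\ell|$. Define
\[
W(t)=v(t)+\frac t\ell\,Z(t),\qquad V_a=J_aW\quad(a=0,1,2,3).
\]
Then $W(0)=W(\ell)=v(0)$. Hence $V_a(0)=V_a(\ell)=J_av(0)$, and these four vectors form an orthonormal basis of $T_xM$.

At each time the vectors $V_a$ are orthogonal and have the same length, so
\[
\sum_a\ip{R(V_a,v)v,V_a}=|W|^2\operatorname{Ric}(v,v)=0 .
\]
Moreover $V_a'=J_aZ/\ell$, and for the same reason $\sum_a\ip{J_aZ,v}^2=|Z|^2$. Therefore
\[
\sum_a|(V_a')^\perp|^2=\frac{4|Z|^2-|Z|^2}{\ell^2}=\frac{3|\nabla\ell|^2}{\ell^2}.
\]
Summing \eqref{eq:IndexLemma} over $a$ yields $\Delta\ell\le3|\nabla\ell|^2/\ell$. Consequently
\[
\Delta(\ell^{-2})=-2\ell^{-3}\Delta\ell+6\ell^{-4}|\nabla\ell|^2\ge0 . \qedhere
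\]
\end{proof}

\subsection{The non-existence of locally minimizing closed geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Let $\gamma$ be a locally minimizing closed geodesic of length $L$ in a hyperk\"ahler 4-manifold $M$. By Lemma~\ref{lem:BY} the curvature vanishes along $\gamma$, so $\gamma$ has no conjugate points. Thus the loops $\gamma_x$ are defined for $x$ in a ball $U$ around $\gamma(0)$. Shrink $U$ so that they all lie, after linear reparametrization, in an open $C^0$ neighbourhood $\mathcal N$ of $\gamma$ that contains no loop shorter than $L$.

The subharmonic function $\ell^{-2}$ attains its maximum at $\gamma(0)$. By the strong maximum principle, $\ell\equiv L$ on $U$. By \eqref{eq:Gradient}, each $\gamma_x$ is then a closed geodesic. It has length $L$ and lies in $\mathcal N$, so it is locally minimizing too. Lemma~\ref{lem:BY} now shows that the curvature vanishes at every $x\in U$. Einstein metrics are real analytic \cite{DK}, so $M$ is flat. This proves the first two statements.

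For the last statement, suppose that a Ricci-flat K3 surface has injectivity radius $\rho$ smaller than its conjugate radius. By Klingenberg's lemma (see \cite{Pet}) it contains a closed geodesic $\gamma$ of length $2\rho$. We have just shown that there are loops $c_k$, shorter than $2\rho$, that converge uniformly to $\gamma$. Length is lower semicontinuous on every subarc, so they still converge to $\gamma$ when parametrized at constant speed.

Split $c_k$ into two arcs of equal length, both starting at $x_k=c_k(0)$. Each arc is shorter than $\rho$, so it lifts under $\exp_{x_k}$ to a path from the origin in the open ball of radius $\rho$. The two lifts end at the same vector, since $\exp_{x_k}$ is injective on that ball. On the other hand, the exponential map is non-singular on the compact set of vectors of length at most $\rho$. So the lifts converge to the lifts of the two halves of $\gamma$, which end at $\rho\gamma'(0)$ and $-\rho\gamma'(0)$. This is a contradiction.
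\end{proof}

\section{Twisted Tubes in Ricci-Flat Manifolds}\label{sec:Tubes}

\subsection{Tubes around flat tori}

Let $A\subset\R^k$ be a lattice, let $\chi:A\to O(n-k)$ be a homomorphism, and let $D_r\subset\R^{n-k}$ be the closed disk of radius $r$. The associated \emph{tube} is the compact flat manifold with boundary
\[
T=(\R^k\times D_r)/A,\qquad a\cdot(u,w)=(u+a,\chi(a)w).
\]
Its fundamental group is $A$, and we denote its metric by $g_0$. We call $a\in A$ \emph{twisted} if $\chi(a)$ fixes no nonzero vector. The twisted tubes of \cite{Cheng} are the case in which $k=1$ and $\chi$ sends a generator to $-\mathrm{id}$.

\begin{lemma}\label{lem:Tube}
Let $a\in A$ be twisted. For every metric $g$ on $T$ that is sufficiently $C^0$-close to $g_0$, the interior of $T$ contains a locally minimizing closed geodesic in the class $a$. If $k=1$, $a$ generates $A$, and $g$ is sufficiently $C^2$-close to $g_0$, then this geodesic is simple and strictly stable.
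\end{lemma}

\begin{proof}
A loop in the class $a$ that passes through $(u,w)$ lifts to a path from $(u,w)$ to $(u+a,\chi(a)w)$. Its $g_0$-length is therefore at least
\[
\bigl(|a|^2+|\chi(a)w-w|^2\bigr)^{1/2}.
\]
Since $a$ is twisted, there is $\eta>0$ such that every loop in the class $a$ that meets $\partial T$ has length at least $|a|+\eta$. The straight loops in $\{w=0\}$ have length $|a|$. If $g$ is $C^0$-close to $g_0$, then loops that meet $\partial T$ are still longer than these. A $g$-shortest loop in the class $a$ exists by compactness, and it must miss $\partial T$. It is thus a locally minimizing closed geodesic.

Now let $k=1$, let $a$ be a generator, and let $g\to g_0$ in $C^2$. Up to shifts of the parameter, the shortest loops converge in $C^2$ to a loop of $g_0$-length $|a|$ in the class $a$. This can only be the core circle, which is simple. Along the core, $Q(V,V)=\int|V'|^2$ for normal fields $V$. No parallel normal field is periodic, so $\int|V'|^2\ge c\int|V|^2$ for some $c>0$. Along the nearby geodesics the parallel transport converges to that of the core and the curvature tends to zero. Hence they are eventually simple and strictly stable.
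\end{proof}

\subsection{Resolving flat orbifolds}

We will use the following published results.

\begin{proposition}[\cite{Arm}]\label{prop:Armstrong}
If a discrete group $\Gamma$ of isometries of $\R^n$ is generated by elements that have fixed points, then $\R^n/\Gamma$ is simply connected.
\end{proposition}

\begin{proposition}\label{prop:CYResolution}
Let $Y$ be the quotient of an abelian threefold by a finite group that preserves a holomorphic volume form and a flat K\"ahler form $\omega_0$ with rational class. Then $Y$ has a projective crepant resolution $\pi:X\to Y$ that is an isomorphism over the regular part, and $\pi_1(X)\cong\pi_1(Y)$. For any K\"ahler class $\kappa$ on $X$, the Ricci-flat K\"ahler metrics in the classes $\pi^*[\omega_0]+t\kappa$ converge to $\pi^*\omega_0$ as $t\downarrow0$, smoothly on compact subsets of the preimage of the regular part. If $X$ is simply connected, then these metrics have holonomy $SU(3)$.
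\end{proposition}

The resolution is given by \cite{BKR}, its fundamental group by \cite{Kol}, the metrics by \cite{Yau}, and their convergence by \cite{Tos,RZ}. The holonomy follows from the decomposition theorem \cite{Bea}, because a simply connected factor has complex dimension at least two.

\begin{proposition}[{\cite[Theorem~1.1]{JK}}]\label{prop:G2Resolution}
Let $M$ be a compact 7-manifold with a torsion-free $G_2$-structure, preserved by a nontrivial involution $\iota$. Suppose that the fixed locus of $\iota$ is non-empty and carries a nowhere vanishing harmonic 1-form. Then $M/\iota$ has a compact resolution $X$ with $\pi_1(X)\cong\pi_1(M/\iota)$, and $X$ has torsion-free $G_2$-structures whose metrics converge in $C^0$ to that of $M/\iota$ away from the exceptional set. If $\pi_1(X)$ is finite, then they have holonomy $G_2$.
\end{proposition}

These metrics are Ricci-flat. By M.\,T.~Anderson's harmonic radius estimate \cite{And} and elliptic regularity, their convergence on any compact domain away from the exceptional set becomes smooth after they are pulled back by suitable embeddings of that domain.

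\subsection{The construction of locally minimizing closed geodesics}

Our first orbifold is of the type classified in \cite{DW}.

\begin{proposition}\label{prop:Orbifold6}
There is a simply connected $Y$ as in Proposition~\ref{prop:CYResolution} whose regular part contains an isometrically embedded tube with $k=2$, $A=\Z+\frac i2\Z\subset\C$, and $\chi(j+\frac i2l)=(-1)^l\,\mathrm{id}$.
\end{proposition}

\begin{proof}
Let $\Lambda\subset\C^3$ be generated by $\Z[i]^3$ together with
\[
s=(\tfrac12,\tfrac12,0),\qquad s'=(0,\tfrac i2,\tfrac i2).
\]
Let $G$ be the group of diagonal matrices with entries $\pm1$ and determinant 1. It preserves $\Lambda$, $\omega_0$ and $dz_1\wedge dz_2\wedge dz_3$, and $[\omega_0]$ is rational on $\C^3/\Lambda$. Put $\Gamma=\Lambda\rtimes G$ and $Y=\C^3/\Gamma$.

The lattice $\Lambda$ is generated by vectors $\lambda$ that have a zero coordinate. For such a $\lambda$, let $d\in G$ negate the other two coordinates. Then both $z\mapsto dz$ and $z\mapsto dz+\lambda$ have fixed points. Maps of this kind generate $\Gamma$, so $Y$ is simply connected by Proposition~\ref{prop:Armstrong}.

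Consider the complex line $\Sigma=\{(\frac14,\frac{1+i}4)\}\times\C$. Its images under $\Gamma$ form a locally finite family of parallel lines. The map $z\mapsto dz+\lambda$ preserves $\Sigma$ exactly when $(\lambda_1,\lambda_2)$ has the value shown here:
\[
\begin{array}{c|cccc}
(d_1,d_2)&(1,1)&(-1,-1)&(1,-1)&(-1,1)\\\hline
(\lambda_1,\lambda_2)&(0,0)&(\frac12,\frac{1+i}2)&(0,\frac{1+i}2)&(\frac12,0)
\end{array}
\]
Modulo $\Z[i]^3$, every vector of $\Lambda$ is one of $0$, $s$, $s'$ and $s+s'=(\frac12,\frac{1+i}2,\frac i2)$. So the last two columns do not occur. The first column occurs with $\lambda_3\in\Z[i]$, and the second with $\lambda_3\in\frac i2+\Z[i]$. In both of these $d_3=1$.

Thus the stabilizer of $\Sigma$ acts freely on it by the translations in $A$, and it acts on the normal directions by $\chi$. A thin neighbourhood of $\Sigma$ projects to the required tube.
\end{proof}

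Our second orbifold is a variation on the dihedral examples of D.~Joyce \cite{Joy}.

\begin{proposition}\label{prop:Orbifold7}
There is a pair $(M,\iota)$ as in Proposition~\ref{prop:G2Resolution} such that $M/\iota$ is simply connected and its regular part contains an isometrically embedded tube with $k=1$ whose generator is twisted.
\end{proposition}

\begin{proof}
Let $\zeta=e^{\pi i/3}=-\xi^2$, and define isometries of $\C^3\times\R$ by
\begin{align*}
\alpha(z_1,z_2,z_3,x)&=(\zeta z_1,\ \zeta z_2,\ \zeta^{-2}z_3,\ x+\tfrac16),\\
\beta(z_1,z_2,z_3,x)&=(\bar z_1,\ -\bar z_2,\ -\bar z_3,\ -x).
\end{align*}
Both preserve the $G_2$-form $dx\wedge\omega_0+\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)$, and $\beta\alpha\beta=\alpha^{-1}$. On the torus $T^7=(\C/\Z[\xi])^3\times\R/\Z$ they generate a dihedral group of order 12. The subgroup $\ip\alpha$ acts freely because it shifts $x$. Let $M=T^7/\ip\alpha$, and let $\iota$ be induced by $\beta$.

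The fixed locus of $\iota$ is the image of the fixed loci of the involutions $\beta\alpha^j$. These consist of flat 3-tori on which $x$ is constant, and each such torus embeds in $M$. So the fixed locus of $\iota$ is a non-empty union of flat tori, and it carries a nowhere vanishing parallel 1-form.

We have $M/\iota=(\C^3\times\R)/\Gamma$, where $\Gamma$ is generated by $\alpha$, $\beta$ and the translations by $\Z[\xi]^3$. Let $\Gamma_0$ be the normal subgroup generated by the elements with fixed points. It contains $\beta$ and $\beta\alpha$, and hence $\alpha$. The commutators of $\alpha$ with translations give $\Z[\xi]^2\times\{0\}\subset\Gamma_0$, because $\zeta-1=\xi$ is a unit. The commutator of $\beta$ with the translation by $(0,0,\xi)$ gives $(0,0,1)\in\Gamma_0$, and conjugating this by $\alpha$ gives $(0,0,\xi^2)\in\Gamma_0$. Hence $\Gamma_0=\Gamma$, and $M/\iota$ is simply connected.

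Finally let $\nu=(1-\xi)^{-1}$. Modulo $\Z[\xi]$ we have
\[
\xi\nu\equiv\nu,\qquad \zeta\nu\equiv\bar\nu\equiv-\nu\not\equiv\nu .
\]
So the orbit of the circle $\{(\nu,\nu,0)\}\times\R/\Z$ under the dihedral group consists of the four disjoint circles $\{(\pm\nu,\pm\nu,0)\}\times\R/\Z$. Its stabilizer is $\ip{\alpha^2}$. The map $\alpha^2$ shifts the circle by $\frac13$ and multiplies its normal vectors by $\xi$. A thin neighbourhood of the circle therefore projects to a tube with $A=\frac13\Z$ and $\chi(\frac13)=\xi\cdot\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Existence}]
Resolve the orbifold of Proposition~\ref{prop:Orbifold6} using Proposition~\ref{prop:CYResolution}. The resolution is simply connected, and its Ricci-flat metrics converge to the flat metric on the tube. The classes $j+\frac i2\in A$, for $1\le j\le N$, are twisted. For small $t$, Lemma~\ref{lem:Tube} gives a locally minimizing closed geodesic in each of them. No two of these classes are multiples of a common element of $A$, so the geodesics have distinct images. This proves (1).

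For (2), resolve the orbifold of Proposition~\ref{prop:Orbifold7} using Proposition~\ref{prop:G2Resolution}, and apply the second part of Lemma~\ref{lem:Tube} to the pulled-back metrics on the tube. The hypotheses of that lemma are open conditions on the metric, which gives the persistence statements.
\end{proof}

\section{Closed Geodesics of Index Zero}\label{sec:IndexZero}

Throughout this section $m\in\{2,3\}$. If $m=2$ let $\Lambda\subset\C^2$ be any lattice, and if $m=3$ let $\Lambda=\Z[\xi]^3$. The group $\Z_m$ acts on $\C^m/\Lambda$ by scalar multiplication. Its fixed points lift to a lattice $P\subset\C^m$. Let $X$ be obtained from $(\C^m/\Lambda)/\Z_m$ by blowing up the singular points, which replaces each of them by a copy of $\C\mathbb P^{m-1}$. Let $E$ be the union of these divisors, and let $r:X\to[0,\infty)$ be the flat distance to $P$.

The form $dz_1\wedge\dots\wedge dz_m$ extends to a holomorphic volume form on $X$, and $X$ is simply connected by Proposition~\ref{prop:Armstrong} and \cite{Kol}. So $X$ is a Kummer K3 surface if $m=2$, and a threefold whose Ricci-flat K\"ahler metrics have holonomy $SU(3)$ if $m=3$.

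\subsection{The Ricci-flat metric near the orbifold limit}

Estimates like those below go back to R.~Kobayashi \cite{Kob}; see also \cite{Lye}, and \cite{KTZ} for the leading term when $m=2$. We prove the version that we need.

Let $\Phi$ be the function with $\Phi'(s)=(1+s^{-m})^{1/m}$ and
\[
\Phi(s)=s-\frac{s^{1-m}}{m(m-1)}+O(s^{1-2m})\qquad(s\to\infty).
\]
For $\eps>0$, the potential $\eps^2\Phi(r^2/\eps^2)$ defines E.~Calabi's complete Ricci-flat metric $k_\eps$ on the blow-up of $\C^m/\Z_m$ \cite{Cal}. Its volume form is the Euclidean one. Let $k_0$ be the flat metric. If $\theta$ is the standard contact form and $g_{FS}$ is the Fubini--Study metric, then
\[
k_\eps=(\tau-\eps^{2m}\tau^{1-m})\Bigl(\frac{dr^2}{r^2}+\theta^2\Bigr)+\tau\,g_{FS},\qquad\tau=(\eps^{2m}+r^{2m})^{1/m}.
\]
We need two properties of these metrics.
\begin{enumerate}
\item[(C1)] For $\eps\ge0$, the function $r$ has no positive local maximum along a geodesic. Indeed, both coefficients above have positive derivative in $r$, so the level sets of $r$ are strictly convex.
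\item[(C2)] For $\eps>0$, we have $H>0$ on vectors tangent to the exceptional divisor. Indeed, the divisor is the fixed set of the isometric circle action $z\mapsto e^{it}z$, so it is totally geodesic, and its metric is $\eps^2g_{FS}$.
\end{enumerate}

Fix $r_0>0$ so that the closed balls of radius $2r_0$ around the points of $P$ are disjoint. Fix a smooth function $\vartheta$ that equals 1 on $[0,r_0]$ and vanishes on $[2r_0,\infty)$. Define
\[
\psi_\eps=\vartheta(r)\bigl(\eps^2\Phi(r^2/\eps^2)-r^2\bigr),\qquad\tilde\omega_\eps=\omega_0+\ddb\psi_\eps .
\]
For small $\eps$, this extends to a K\"ahler form on $X$ whose metric $\tilde g_\eps$ equals $k_\eps$ on $\{r\le r_0\}$. Let $g_\eps$ be the Ricci-flat K\"ahler metric in the same class \cite{Yau}, and let $\omega_\eps$ be its K\"ahler form. Below, constants are independent of $\eps$.

\begin{proposition}\label{prop:Gluing}
For small $\eps$ the following hold.
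\begin{enumerate}
\item $|\nabla^j(g_\eps-\tilde g_\eps)|\le C_j\eps^{2m-2-j}$ for all $j\ge0$, measured with $\tilde g_\eps$.
\item On $\C^m\setminus P$ we have $\omega_\eps=\omega_0+\ddb u_\eps$, where $\eps^{-2m}u_\eps$ is $\Lambda$-periodic and bounded in $C^\infty_{\mathrm{loc}}$ as $\eps\to0$. Every subsequential limit $u$ of $\eps^{-2m}u_\eps$ has constant Laplacian, and for each $p\in P$ the function
\[
u+\frac{|z-p|^{2-2m}}{m(m-1)}
\]
extends smoothly across $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The forms $\tilde\omega_\eps^m$ and $\omega_0^m$ agree outside $\{r_0\le r\le2r_0\}$, and on that set $\psi_\eps$ and all its derivatives are $O(\eps^{2m})$. Hence $\omega_\eps^m=c_\eps\omega_0^m=(1+h)\tilde\omega_\eps^m$, where $c_\eps=1+O(\eps^{2m})$ is a constant, and $h$ and all its derivatives are $O(\eps^{2m})$. The metrics $\tilde g_\eps$ have uniformly bounded Ricci curvature and diameter, and their volume is bounded below. So they satisfy uniform Sobolev and Poincar\'e inequalities \cite[Chapter~7]{Pet}.

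By Yau's theorem there are smooth solutions $\varphi_t$, depending continuously on $t\in[0,1]$, of
\begin{equation}\label{eq:MA}
(\tilde\omega_\eps+\ddb\varphi_t)^m=(1+th)\tilde\omega_\eps^m,\qquad\int_X\varphi_t\,\tilde\omega_\eps^m=0 .
\end{equation}
Here $\varphi_0=0$, and $\varphi_1$ gives $\omega_\eps$. Subtracting $\tilde\omega_\eps^m$ turns \eqref{eq:MA} into the linear equation
\begin{equation}\label{eq:Linear}
\ddb\varphi_t\wedge\sum_{j=0}^{m-1}(\tilde\omega_\eps+\ddb\varphi_t)^j\wedge\tilde\omega_\eps^{m-1-j}=th\,\tilde\omega_\eps^m .
\end{equation}
Put $f=\eps^{-2m}\varphi_t$. Multiply \eqref{eq:Linear} by $f|f|^{q-2}$, integrate by parts, and discard the non-negative terms with $j\geq 1$. This gives
\[
\int_X\bigl|\nabla|f|^{q/2}\bigr|^2\le Cq\int_X|f|^{q-1}\qquad(q\ge2).
\]
For $q=2$ the Poincar\'e inequality yields $\|f\|_{L^2}\le C$. Moser iteration then yields $\|f\|_{L^\infty}\le C$, that is,
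\begin{equation}\label{eq:C0}
|\varphi_t|\le C\eps^{2m}.
\end{equation}

The rescaled metrics $\eps^{-2}\tilde g_\eps$ have uniformly bounded geometry. Take H\"older norms with respect to them, and put $\hat\varphi_t=\eps^{-2}\varphi_t$. There is a fixed $\delta>0$ such that, as long as $\|\hat\varphi_t\|_{C^{2,1/2}}\le\delta$, equation \eqref{eq:Linear} is uniformly elliptic with bounded $C^{0,1/2}$ coefficients. In that case the Schauder estimates and \eqref{eq:C0} give
\[
\|\hat\varphi_t\|_{C^{2,1/2}}\le C\bigl(\|\hat\varphi_t\|_{C^0}+\|h\|_{C^{0,1/2}}\bigr)\le C\eps^{2m-2},
\]
which is less than $\delta/2$ for small $\eps$. By continuity in $t$, this bound holds for all $t\in[0,1]$. Differentiating \eqref{eq:MA} and applying the Schauder estimates again gives $\|\hat\varphi_1\|_{C^j}\le C_j\eps^{2m-2}$ for all $j$. This is (1).

For (2), let $u_\eps=\psi_\eps+\varphi_1$. The cases $j=0,1$ of (1) show that on compact subsets of $\C^m\setminus P$ the coefficients of \eqref{eq:Linear} are bounded in $C^1$ without any rescaling. So \eqref{eq:C0} and the same Schauder argument show that $\eps^{-2m}\varphi_1$ is bounded in $C^\infty_{\mathrm{loc}}$ there. The same is true of $\eps^{-2m}\psi_\eps$. Expanding $(\omega_0+\ddb u_\eps)^m=c_\eps\omega_0^m$ to first order shows that any limit $u$ has constant Laplacian. By \eqref{eq:C0} and the expansion of $\Phi$, the function displayed in (2) is bounded near $p$. It has constant Laplacian, so its singularity at $p$ is removable.
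\end{proof}

\subsection{The leading term of the curvature}

For a unit vector $v\in\C^m$, let $\Delta_v=\partial_v^2+\partial_{Jv}^2$ be the Laplacian along the complex line $\C v$. Define
\[
S_v(z)=\sum_{p\in P}\Delta_v^2\,|z-p|^{2-2m}.
\]
The terms are $O(|p|^{-2m-2})$, so the series converges to a $P$-periodic harmonic function on $\C^m\setminus P$.

\begin{lemma}\label{lem:Poles}
$S_v$ is not constant on any line segment in $\C^m\setminus P$ with direction $v$.
\end{lemma}

\begin{proof}
Parametrize the line as $x+tv$, and write
\[
N_p(t)=|x+tv-p|^2=(t-t_p)^2+d_p^2,
\]
where $d_p$ is the distance from $p$ to the line. Let $\sigma_p\le d_p^2$ be the squared distance from $p$ to the complex line $x+\C v$. On that complex line, $|z-p|^2=\varrho+\sigma_p$, where $\varrho$ is the squared distance to the projection of $p$. For a function $F(\varrho)$ we have $\Delta_v^2F=16(\varrho^2F''''+4\varrho F'''+2F'')$. Hence the term of $S_v(x+tv)$ that belongs to $p$ is $16m(m-1)$ times
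\begin{equation}\label{eq:Term}
(m+1)(m+2)\frac{(N_p-\sigma_p)^2}{N_p^{m+3}}-4(m+1)\frac{N_p-\sigma_p}{N_p^{m+2}}+\frac2{N_p^{m+1}} .
\end{equation}

This is a rational function of $t$. Its only possible poles are $t_p\pm id_p$, which have modulus $|x-p|$. For $t$ in a bounded subset of $\C$ it is $O(|p|^{-2m-2})$ as $|p|\to\infty$. So $t\mapsto S_v(x+tv)$ extends to a meromorphic function on $\C$.

Since $m\ge2$, we can choose $q\in P$ with $\sigma_q>0$, and then $d_q>0$. The terms that can have a pole at $t_q+id_q$ are the finitely many with $N_p=N_q$. In the sum of \eqref{eq:Term} over these $p$, the coefficient of $N_q^{-m-3}$ is
\[
(m+1)(m+2)\sum_{N_p=N_q}\sigma_p^2>0 .
\]
Thus the meromorphic function has a pole, and it cannot be constant on an interval.
\end{proof}

\begin{proposition}\label{prop:NoFlatGeodesic}
For all sufficiently small $\eps$, there is no geodesic $\gamma:\R\to(X,g_\eps)$ with $H(\gamma')\equiv0$.
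\end{proposition}

\begin{proof}
Suppose that such geodesics $\gamma_\eps$ exist for a sequence $\eps\to0$. We pass to subsequences freely. Let $\rho_\eps$ be the supremum of $r$ along $\gamma_\eps$. There are three cases.

First suppose that $\rho_\eps/\eps\to0$. By Proposition~\ref{prop:Gluing}(1), near each component of $E$ the metrics $\eps^{-2}g_\eps$ converge smoothly to $k_1$. The rescaled geodesics converge to a geodesic in the exceptional divisor with $H\equiv0$. This contradicts (C2).

Next suppose that $\rho_\eps\le r_0/2$ and that $\eps/\rho_\eps$ tends to some $b\in[0,\infty)$. Rescale by $\rho_\eps^{-1}$. By the cases $j=0,1$ of Proposition~\ref{prop:Gluing}(1), the rescaled metrics on the annulus $\{\frac12\le r/\rho_\eps\le2\}$ converge in $C^1$ to $k_b$. Choose points of $\gamma_\eps$ at which $r/\rho_\eps\to1$. Segments of $\gamma_\eps$ centred at those points converge to a geodesic of $k_b$ along which $r$ attains the maximum value 1. This contradicts (C1).

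In the remaining case, each $\gamma_\eps$ meets $\{r\ge r_0/2\}$. By Proposition~\ref{prop:Gluing}(2), $g_\eps$ converges smoothly to the flat metric away from $E$. So suitable segments of $\gamma_\eps$ of a fixed length, lifted to $\C^m$, converge in $C^1$ to a line segment in $\C^m\setminus P$. Let $v$ be its direction. The curvature of a K\"ahler metric with potential $|z|^2+u_\eps$ is linear in the fourth derivatives of $u_\eps$, up to terms of higher order, and explicitly
\[
H(w)=-\tfrac18\Delta_w^2u_\eps+O(\eps^{4m})
\]
locally uniformly. Dividing $H(\gamma_\eps')=0$ by $\eps^{2m}$ shows that $\Delta_v^2u=0$ on the segment, where $u$ is a limit as in Proposition~\ref{prop:Gluing}(2).

By that proposition, $\Delta_v^2u+S_v/(m(m-1))$ extends across $P$ to a $\Lambda$-periodic harmonic function. It is therefore constant. Hence $S_v$ is constant on the segment, which contradicts Lemma~\ref{lem:Poles}.
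\end{proof}

\subsection{The non-existence of long closed geodesics of index zero}

\begin{proof}[Proof of Theorem~\ref{thm:IndexZero}]
Fix $\eps$ small enough for Proposition~\ref{prop:NoFlatGeodesic} to apply.

Let $m=2$. If (1) failed in every neighbourhood of $g_\eps$, there would be Ricci-flat metrics on $X$ converging smoothly to $g_\eps$, each with a closed geodesic $\gamma_k$ of index zero. These metrics are hyperk\"ahler, so their curvature vanishes along $\gamma_k$ by Lemma~\ref{lem:BY}. After passing to a subsequence, the initial vectors of the $\gamma_k$ converge. The limit defines a complete geodesic of $g_\eps$ along which the curvature vanishes. This contradicts Proposition~\ref{prop:NoFlatGeodesic}.

Let $m=3$. If (2) failed in every neighbourhood of $g_\eps$, there would be metrics converging smoothly to $g_\eps$ with closed geodesics $\gamma_k$ of index zero and lengths $L_k\to\infty$. Pass to a limit $\gamma:\R\to(X,g_\eps)$ as before. Any compactly supported field along $\gamma$ is a limit of fields along the $\gamma_k$ that are supported in one fixed interval. Once $L_k$ exceeds the length of that interval, these extend to periodic fields, on which the index form is non-negative. So $\gamma$ satisfies hypothesis (b) of Lemma~\ref{lem:Vanishing}. Hence $R(\cdot,\gamma')\gamma'=0$, and in particular $H(\gamma')\equiv0$. This again contradicts Proposition~\ref{prop:NoFlatGeodesic}.
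\end{proof}

\end{document}
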